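\documentclass[11pt,a4paper,leqno]{amsart}

\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}
\usepackage{palatino}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\spt}{\operatorname{spt}}
\newcommand{\Lip}{\operatorname{Lip}}

\numberwithin{equation}{section}

\swapnumbers
\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[equation]{Remark}

\title[Square function estimates which imply uniform rectifiability]{The square function estimates which imply uniform rectifiability}
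\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine, in every dimension and co-dimension, the even homogeneous Calder\'on--Zygmund kernels whose square function estimate forces an ADR measure to be uniformly rectifiable. The only obstruction is the product of a plane and a Cantor set. In co-dimension one this is the sharp converse, for each individual kernel, to the estimates of Hofmann--Mitrea--Mitrea--Morris and Martikainen--Mourgoglou. In the plane every non-zero kernel of this type characterises uniform rectifiability.
\end{abstract}

\maketitle

\section{Introduction}

Our square functions are built from the classical homogeneous kernels, which we allow to be vector-valued.
\begin{defn}
A \emph{kernel} is a function $S \in C^1(\R^d \setminus \{0\}; \R^q)$ with $S(\lambda x) = \lambda^{-d}S(x)$ for $\lambda > 0$. It is a \emph{Calder\'on--Zygmund (CZ) kernel} if its integral over the unit sphere is zero. In that case $T$ denotes convolution with $\textup{p.v.}\,S$, and the \emph{symbol} $m$ is the Fourier transform of $\textup{p.v.}\,S$.
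\end{defn}
The symbol is continuous on $\R^d \setminus \{0\}$ and homogeneous of degree zero. If $S$ is even, then $m$ is even and $\R^q$-valued. When we say that $m$ is constant on a subspace, the origin is left out.

Fix integers $0 < n < d$. A measure $\mu$ in $\R^d$ with support $E$ is $n$-Ahlfors--David regular ($n$-ADR) if $C_0^{-1}r^n \le \mu(B(x,r)) \le C_0r^n$ for all $x \in E$ and $r > 0$. In particular, $E$ is unbounded. Balls are closed, and $B_R = B(0,R)$.
\begin{defn}
An $n$-ADR measure $\mu$ is \emph{uniformly rectifiable} ($n$-UR) if there is $C$ such that every ball $B(x,r)$, $x \in E$, meets some $C$-Lipschitz image of an $n$-dimensional ball of radius $r$ in a set of $\mu$-measure at least $r^n/C$.
\end{defn}

For $x \notin E$ put $T_{S,\mu}f(x) = \int S(x-y)f(y)\,d\mu(y)$. The square function estimate for the pair $S$, $\mu$ reads
\begin{equation}\label{eq:SF}
\int_{\R^d \setminus E} |T_{S,\mu}f(x)|^2 d(x,E)^{d-n}\,dx \lesssim \int |f|^2\,d\mu, \qquad f \in L^2(\mu).
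\end{equation}
By the $T1$ theorem \cite[Theorem 3.2]{HMMM}, it holds if and only if
\begin{equation}\label{eq:t1}
\sup_{z \in E,\, r > 0} \frac{1}{r^n}\int_{B(z,r) \setminus E} |T_{S,\mu}1(x)|^2 d(x,E)^{d-n}\,dx < \infty.
\end{equation}
Let us say that $S$ \emph{annihilates} a $k$-plane $L$, $0 \le k < d$, if
\[
\int_L S(x-y)\,d\HH^k(y) = 0 \qquad \text{for all } x \notin L.
\]
Martikainen and Mourgoglou \cite{MM} proved that \eqref{eq:SF} holds for every $n$-UR measure if $S$ annihilates all $n$-planes. We ask when \eqref{eq:SF}, for one given kernel, implies that $\mu$ is $n$-UR. It does not if $S$ annihilates an $(n-1)$-plane, since then the kernel cannot see the product of this plane with a Cantor set. It turns out that nothing else can go wrong.

\begin{thm}\label{thm:main}
Let $0 < n < d$ be integers and let $S$ be an even CZ kernel in $\R^d$. The following are equivalent.
\begin{enumerate}
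\item[(a)] Every $n$-ADR measure which satisfies \eqref{eq:SF} is $n$-UR.
\item[(b)] The kernel $S$ annihilates no $(n-1)$-plane.
\item[(c)] The symbol $m$ is not constant on any subspace of dimension $d-n+1$.
\end{enumerate}
\end{thm}

In co-dimension one we obtain the complete list of the kernels which characterise uniform rectifiability.

\begin{cor}\label{cor:main}
Let $S$ be a kernel in $\R^{n+1}$. The following are equivalent.
\begin{enumerate}
\item[(a)] An $n$-ADR measure satisfies \eqref{eq:SF} if and only if it is $n$-UR.
\item[(b)] The kernel $S$ annihilates every $n$-plane and no $(n-1)$-plane.
\item[(c)] $S$ is an even CZ kernel whose symbol is not constant on any great circle.
\end{enumerate}
In particular, \textup{(a)} holds for every non-zero even CZ kernel in $\R^2$.
\end{cor}

The model for this corollary is the theorem of David and Semmes \cite[Theorem I.2.41]{DS} on the ``usual square function estimate'', in which $S$ is the gradient of the Riesz kernel $x/|x|^{n+1}$ in $\R^{n+1}$. Hofmann, Mitrea, Mitrea and Morris \cite{HMMM} extended the implication from UR to \eqref{eq:SF} to $S = \nabla K$, where $K \in C^2(\R^{n+1}\setminus\{0\})$ is any odd function which is homogeneous of degree $-n$. By Corollary \ref{cor:main}, the converse of their theorem holds for $K$ exactly when there is no $(n-1)$-dimensional subspace $V$ with $\int_{x+V}K\,d\HH^{n-1} = 0$ for all $x \notin V$.

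As far as we know, the earlier converses for a single estimate \eqref{eq:SF} all concern harmonic potentials. This includes the recent work of Jaye and Wang \cite{JW} on planar measures which are not ADR. Other square functions which characterise uniform rectifiability, built from densities or from regularised distances, appear in \cite{CGLT} and \cite{DEM}. The parallel question for singular integrals is the David--Semmes problem. For the Riesz transform it was solved in co-dimension one in \cite{NTV}, and a solution in higher co-dimension is announced in \cite{OA}. We do not use these results.

The proof of David and Semmes has three steps:
\begin{enumerate}
\item By compactness, at most locations and scales $\mu$ is close to a measure $\nu$ for which $T_{S,\nu}1 = 0$ off the support.
\item The components of $\R^{n+1} \setminus \spt\nu$ are convex for such $\nu$. Harmonicity is used here.
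\item Approximate convexity of the complement implies uniform rectifiability.
\end{enumerate}
For general kernels the second step is false (see Remark \ref{rem:ex}), and we make no attempt to classify the limit measures. Instead, we show that every compact invariant family of them contains one flat measure which is isolated in a suitable sense. We then use the square summability in \eqref{eq:t1} to show that, after coming close to this flat measure, most of $\mu$ stays close to it. Both parts rest on Lemma \ref{lem:reverse}. It bounds Tolsa's $\alpha$-numbers \cite{T1} by the square function, and so reverses the pointwise estimate at the heart of \cite{MM}.

Several ideas are borrowed. Finding flat pieces with a touching ball, and propagating flatness from large scales to small ones, follow Preiss \cite{P} and Tolsa \cite{T2}. Linearisation at a plane and the role of least density come from the regularity theory of De Giorgi and Allard \cite{Al}. Freezing a Radon--Nikodym derivative by a blow-up is as in \cite{DR} and \cite{ADHR}, and the latter paper also uses conditions on the restriction of a symbol to subspaces. Controlling the rotation of approximating planes by a square function goes back to \cite{DS1} and \cite{Le}.

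\begin{rem}\label{rem:ex}
(i) In every $\R^{n+1}$ a single real-valued kernel characterises uniform rectifiability. Take $m(\xi) = \sum_j |\xi|^2/(|\xi|^2+\xi_j^2)$ minus its mean. On a great circle the Fourier coefficient of order $2k \ge 2$ is $\sum_j b_jz_j^k$, where $b_j > 0$ and some $z_j \ne 0$. These numbers cannot all vanish. On the other hand, for $n \ge 2$ no single real combination of second derivatives of the Newtonian kernel works, because every ellipsoid has a circular section.

(ii) Let $\nu$ be the measure $dx_1$ on both branches of the hyperbola $x_2^2 = 1+x_1^2$. For $|t| < 1$ its image under $x \mapsto x_1+tx_2$ has the constant density $2/(1-t^2)$, and so $\widehat\nu = 0$ on $\{|\xi_2| < |\xi_1|\}$. Thus $T_{S,\nu}1 = 0$ off the hyperbola whenever $m$ is smooth and is constant near the complementary cone.

(iii) If $d-n \ge 2$, only the one-sided statement of Theorem \ref{thm:main} is possible. Indeed, if \eqref{eq:SF} holds on all $n$-planes, then by scaling $S$ annihilates them. Hence $m$ is constant on all subspaces of dimension $d-n$ (see \eqref{eq:ann}), and $S = 0$.

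(iv) The theorem of \cite{MM} also covers other homogeneities and kernels which are not of convolution form. We do not treat these.
\end{rem}

\section{Proof of the main theorem}

In this section we state two propositions and deduce Theorem \ref{thm:main} and Corollary \ref{cor:main} from them. The propositions are proved in Sections \ref{sec:drift} and \ref{sec:isol}. Implicit constants may depend on $n$, $d$, $S$, $C_0$ and, once it has been chosen, on the flat measure $\sigma_0$ below. Measures are regarded as outer measures.

\subsection*{Notation}
Let $\X$ be the set of $n$-ADR measures $\nu$ with constant $C_0$ and with $0 \in \spt\nu$. It is compact and metrisable under weak convergence, and convergence in $\X$ implies local Hausdorff convergence of the supports. For $x \in \spt\nu$ and $r > 0$ define $\nu_{x,r} \in \X$ by $\nu_{x,r}(A) = r^{-n}\nu(x+rA)$. A subset of $\X$ is \emph{invariant} if it is stable under all these operations. If $\Phi$ is a function on $\X$ and the measure $\nu$ is understood, we write $\Phi(x,r) = \Phi(\nu_{x,r})$.

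A \emph{flat measure} has the form $c\HH^n|_L$, where $L$ is an $n$-plane and the \emph{density} $c$ is positive. For a signed measure $\Gamma$ set
\[
\|\Gamma\|_R = R^{-n-1}\sup\Big\{\Big|\int f\,d\Gamma\Big|\colon \Lip(f) \le 1,\ \spt f \subset B_R\Big\}.
\]
For $\nu \in \X$ we define
\begin{align*}
\alpha(\nu) &= \inf_{\sigma \text{ flat}} \|\nu-\sigma\|_1, \qquad \alpha^*(\nu) = \int_1^\infty \alpha(\nu_{0,t})\,t^{-3/2}\,dt,\\
s(\nu)^2 &= \int_{\R^d \setminus \spt\nu} |T_{S,\nu}1(x)|^2 d(x,\spt\nu)^{2(d-n)}e^{-|x|}\,dx.
\end{align*}
Given a flat measure $\sigma_0 \in \X$, we also put
\[
D(\nu) = \inf\{\|\nu-\sigma\|_1\colon \sigma \text{ is a translate of } \sigma_0\}.
\]
These four functions are continuous on $\X$. For $s$ this follows from dominated convergence, since $|T_{S,\nu}1(x)| \lesssim d(x,\spt\nu)^{n-d}$. Clearly $\alpha \le D$, and for $\Phi \in \{\alpha,\alpha^*,D\}$ we have
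\begin{equation}\label{eq:mono}
\Phi(x,r) \le (t/r)^{n+1}\Phi(y,t) \qquad \text{if } B(x,r) \subset B(y,t).
\end{equation}
We recall a standard fact, which is proved by testing with bump functions (see \cite{T1}, \cite{MM}). If $\nu \in \X$, $\|\nu - c\HH^n|_L\|_1 \le \epsilon$ and $\epsilon$ is small, then
\begin{equation}\label{eq:bilat}
c \sim 1, \qquad \sup_{x \in \spt\nu \cap B_{1/2}} d(x,L) + \sup_{x \in L \cap B_{1/2}} d(x,\spt\nu) \lesssim \epsilon^{1/(n+1)}.
\end{equation}

\subsection*{The two propositions}
In both statements $S$ is an even CZ kernel which satisfies condition (c) of Theorem \ref{thm:main}.

\begin{prop}[Isolation property]\label{prop:isol}
Let $\F \subset \X$ be non-empty, compact and invariant, and suppose that $s = 0$ on $\F$. Then there is a flat measure $\sigma_0 \in \F$ with the following property. If $\kappa > 0$ and $\delta > 0$ is small enough depending on $\kappa$, then
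\[
\nu \in \F, \quad \sup_{R \ge 1} D(\nu_{0,R}) \le \delta \qquad \Longrightarrow \qquad \alpha(\nu) < \kappa\delta.
\]
\end{prop}

\begin{prop}[Drift estimate]\label{prop:drift}
Let $\sigma_0 \in \X$ be flat. There is $\kappa_0 > 0$ such that the following holds for $0 < \kappa, \delta \le \kappa_0$. Let $\nu \in \X$ and $F \subset \spt\nu \cap B_{1/100}$. Suppose that for each $x \in F$ there is $r_x \in (0,1]$ such that
\begin{gather*}
D(x,1) + \alpha^*(x,1) \le \kappa\delta, \qquad D(x,r_x) = \delta,\\
\alpha(x,r) \le \kappa\delta \quad \text{and} \quad D(x,r) \le \delta \qquad \text{for } r_x \le r \le 1.
\end{gather*}
Let $\mathcal{R}$ be the set of $(y,r) \in \spt\nu \times (0,1]$ with $r_x + |x-y| < 10r$ for some $x \in F$. Then
\[
\nu(F) \lesssim \kappa^2 + \delta^{-2}\iint_{\mathcal{R}} s(y,r)^2\,d\nu(y)\frac{dr}{r}.
\]
\end{prop}

We need one more observation. Let $S$ be a CZ kernel, $V \ne \R^d$ a subspace and $\xi \in V$. Then, as distributions on $V^\perp \setminus \{0\}$,
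\begin{equation}\label{eq:slice}
\int_V S(v+t)e^{-i\xi\cdot v}\,dv = \big(m(\xi+\cdot)|_{V^\perp}\big)^{\vee}(t).
\end{equation}
To see this, test in $t$, insert the factor $e^{-\epsilon|v|^2}$, use Parseval's identity and let $\epsilon \to 0$. A distribution is supported at the origin if and only if its Fourier transform is a polynomial. So the case $\xi = 0$ gives
\begin{equation}\label{eq:ann}
S \text{ annihilates } V \quad \Longleftrightarrow \quad m \text{ is constant on } V^\perp.
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By \eqref{eq:ann}, (b) and (c) are equivalent. Suppose that $S$ annihilates an $(n-1)$-dimensional subspace $V$. In a $2$-plane of $V^\perp$ take the four-corner Cantor set $\mathcal{C}$ with one corner at the origin. Let $\mu$ be the product of $\HH^{n-1}|_V$ and the restriction of $\HH^1$ to $\bigcup_{k \ge 0}4^k\mathcal{C}$. This measure is $n$-ADR and not $n$-UR. By Fubini's theorem $T_{S,\mu}1 = 0$ off its support, so \eqref{eq:t1} and \eqref{eq:SF} hold. Hence (a) implies (b).

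From now on assume (c), and let $\mu$ be an $n$-ADR measure which satisfies \eqref{eq:t1}. We first check that
\begin{equation}\label{eq:scar}
\int_{B(z,R)}\int_0^R s(x,r)^2\,\frac{dr}{r}\,d\mu(x) \lesssim R^n, \qquad z \in E,\ R > 0.
\end{equation}
With $H(y) = |T_{S,\mu}1(y)|\,d(y,E)^{d-n} \lesssim 1$ we have
\begin{equation}\label{eq:sform}
s(x,r)^2 = r^{-d}\int H(y)^2e^{-|x-y|/r}\,dy.
\end{equation}
The points $y \notin B(z,2R)$ contribute $O(r/R)$ to \eqref{eq:sform}. For the other points use \eqref{eq:t1} and the bound $\int_0^\infty\int r^{-d-1}e^{-|x-y|/r}\,d\mu(x)\,dr \lesssim d(y,E)^{n-d}$. This proves \eqref{eq:scar}.

Fix $\epsilon_0 > 0$. We will show that there is $j$ such that
\begin{equation}\label{eq:JN}
\mu\Big(\Big\{x \in B(z,R) \cap E\colon \int_0^R (\alpha(x,t)-\epsilon_0)_+\frac{dt}{t} \le j\Big\}\Big) \ge \frac{R^n}{j}
\end{equation}
for all $z \in E$ and $R > 0$. This is enough. Indeed, call a David--Christ cube $Q \subset E$ with centre $c_Q$ bad if $\alpha(c_Q,2\ell(Q)) > 2\cdot 3^{n+1}\epsilon_0$. By \eqref{eq:mono} and \eqref{eq:JN}, a fixed proportion of the points of any cube lie in only boundedly many of its bad subcubes. The John--Nirenberg lemma \cite[Lemma IV.1.12]{DS} says that this implies the Carleson packing condition for the bad cubes. As $\epsilon_0$ is arbitrary, \eqref{eq:bilat} shows that $E$ satisfies the bilateral weak geometric lemma. By \cite[Theorem I.2.4]{DS}, this is equivalent to uniform rectifiability.

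\smallskip
\emph{Step 1: a range of scales on which the square function is small.}
Suppose that \eqref{eq:JN} fails for every $j$, on a ball $B(z_j,R_j)$. Put $\mu_j = \mu_{z_j,R_j}$ and $E_j = \spt\mu_j$. Below, $\alpha$, $D$ and $s$ refer to $\mu_j$. Let
\[
N_j(x,r) = \int_r^1 (\alpha(x,t)-\epsilon_0)_+\frac{dt}{t},
\]
so that
\begin{equation}\label{eq:fail}
\mu_j(\{x \in E_j \cap B_1\colon N_j(x,0) \le j\}) < 1/j.
\end{equation}
By \eqref{eq:scar} and the pigeonhole principle there is $k_j \in [j/4,j/2]$ such that the part of $(E_j \cap B_1) \times (0,1]$ where $|N_j-k_j| < \sqrt j$ carries at most $Cj^{-1/2}$ of the measure $s^2\,d\mu_j\,dr/r$. For $\ell \ge 2$ define
\[
\W_j^\ell = \{(x,r) \in E_j \times (0,1]\colon |x| \le 1-1/\ell,\ |N_j(x,r)-k_j| \le \ell\}.
\]
For each fixed $\ell$ we then have
\begin{equation}\label{eq:W1}
\lim_{j \to \infty}\iint_{\W_j^\ell} s^2\,d\mu_j\frac{dr}{r} = 0.
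\end{equation}
Moreover, given $\ell$ and $A \ge 1$, there is $\ell'$ such that for large $j$
\begin{equation}\label{eq:W2}
(x,r) \in \W_j^\ell,\ \ y \in E_j \cap B(x,Ar),\ \ \frac rA \le t \le Ar \quad \Longrightarrow \quad (y,t) \in \W_j^{\ell'}.
\end{equation}
Indeed, translating the test functions shows that $|\alpha(x,u)-\alpha(y,u)| \lesssim |x-y|/u$, and so $|N_j(x,r)-N_j(y,t)| \lesssim_A 1$. Also, $N_j(x,r) \lesssim \log(1/r)$ forces $r \to 0$ uniformly on $\W_j^\ell$ as $j \to \infty$.

\smallskip
\emph{Step 2: the family of limit measures.}
For $\U \subset \X$ put
\[
P_j^\ell(\U) = \mu_j\Big(\bigcup\{B(x,r)\colon (x,r) \in \W_j^\ell,\ (\mu_j)_{x,r} \in \U\}\Big).
\]
Call $\U$ \emph{negligible} if $\lim_j P_j^\ell(\U) = 0$ for every $\ell$. Let $\F$ consist of the measures in $\X$ which have no negligible neighbourhood. Then $\F$ is compact, and every compact set disjoint from $\F$ is negligible. By \eqref{eq:fail}, the function $N_j(x,\cdot)$ takes the value $k_j$ for most $x \in E_j \cap B_{1/2}$. Hence $\X$ is not negligible, and $\F \ne \emptyset$.

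The set $\F$ is invariant. To see this, let $\nu \in \F$, $z \in \spt\nu$ and $t > 0$, and let $\mathcal{V}$ be a neighbourhood of $\nu_{z,t}$. For every $\nu'$ in some neighbourhood $\U$ of $\nu$ there is $z' \in \spt\nu' \cap B(z,1)$ with $\nu'_{z',t} \in \mathcal{V}$. By \eqref{eq:W2}, each ball in the definition of $P_j^\ell(\U)$ lies in a fixed dilate of a ball in the definition of $P_j^{\ell'}(\mathcal{V})$. The $5r$-covering lemma gives $P_j^\ell(\U) \lesssim_{z,t} P_j^{\ell'}(\mathcal{V})$, so $\mathcal{V}$ is not negligible.

Finally, $s = 0$ on $\F$. Indeed, \eqref{eq:sform} gives $s(x,r) \lesssim s(y,t)$ for $y \in E_j \cap B(x,r)$ and $r \le t \le 2r$. So the open set $\{s > \eta\}$ is negligible for each $\eta > 0$, by \eqref{eq:W1} and \eqref{eq:W2}.

\smallskip
\emph{Step 3: the contradiction.}
Take $\sigma_0 \in \F$ from Proposition \ref{prop:isol}. Fix a small $\kappa$, and then $\delta$ so small that both propositions apply and $\kappa\delta \le \epsilon_0$. The compact sets
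\[
\mathcal{K}_A = \{\nu \in \X\colon \alpha(\nu) \ge \kappa\delta,\ D(\nu_{0,R}) \le \delta \text{ for } 1 \le R \le A\}
\]
decrease as $A$ grows, and their intersection misses $\F$. So we can fix $A \ge 1$ such that $\mathcal{K}_A$ misses $\F$ and is therefore negligible. Choose a neighbourhood $\U$ of $\sigma_0$ such that
\[
D(\nu_{x,R}) + \alpha^*(\nu_{x,1}) < \kappa\delta \qquad \text{for } \nu \in \U,\ x \in \spt\nu \cap B_{1/100},\ 1 \le R \le A.
\]
The set $\U$ is not negligible. By the covering lemma there are $\ell$ and $\eta > 0$ with the following property. For infinitely many $j$ we can find finitely many pairs $(x_k,t_k) \in \W_j^\ell$ such that $(\mu_j)_{x_k,t_k} \in \U$, the balls $B(x_k,20t_k)$ are disjoint, and $\sum_k t_k^n \ge \eta$.

For $x \in E_j \cap B(x_k,t_k/100)$ let $r_x$ be the largest $r \le t_k$ with $\alpha(x,r) \ge \kappa\delta$ or $D(x,r) \ge \delta$. Put $r_x = 0$ if there is none. The function $N_j(x,\cdot)$ is constant on $[r_x,t_k]$. So by \eqref{eq:W2} we have $(x,r) \in \W_j^{\ell'}$ for all positive $r \in [r_x,t_k]$, where $\ell'$ does not depend on $j$. There are three kinds of points.
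\begin{itemize}
\item If $r_x = 0$, then $N_j(x,0) \le k_j+\ell' \le j$. By \eqref{eq:fail} these points have measure at most $1/j$.
\item If $\alpha(x,r_x) = \kappa\delta$, then $(\mu_j)_{x,r_x} \in \mathcal{K}_A$. These points have measure at most $P_j^{\ell'}(\mathcal{K}_A)$, which tends to zero.
\item At the remaining points $D(x,r_x) = \delta$. Apply Proposition \ref{prop:drift} to each $(\mu_j)_{x_k,t_k}$. After scaling back, the regions $\mathcal{R}$ are disjoint, and by \eqref{eq:W2} they lie in $\W_j^{\ell''}$ for a fixed $\ell''$. By \eqref{eq:W1} these points have measure at most $C\kappa^2\sum_k t_k^n + o(1)$.
\end{itemize}
Altogether $\sum_k t_k^n \lesssim \kappa^2\sum_k t_k^n + o(1)$ as $j \to \infty$, with a constant independent of $\kappa$. For small $\kappa$ this contradicts $\sum_k t_k^n \ge \eta$. Thus \eqref{eq:JN} holds.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
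If $L$ is a hyperplane, then $\int_L S(x-y)\,d\HH^n(y)$ equals $d(x,L)^{-1}$ times the integral of $S$ over a hemisphere. So \eqref{eq:t1} holds for $\HH^n|_L$ only if $S$ annihilates $L$, and in that case $S$ is a CZ kernel. By \eqref{eq:ann}, a CZ kernel annihilates all hyperplanes if and only if it is even. Hence each of the three conditions implies that $S$ is an even CZ kernel which annihilates all hyperplanes. For such a kernel every $n$-UR measure satisfies \eqref{eq:SF} by \cite{MM}, and the equivalence follows from Theorem \ref{thm:main}.
\end{proof}

\section{Proof of the drift estimate}\label{sec:drift}

For the rest of the paper $S$ is an even CZ kernel which satisfies condition (c) of Theorem \ref{thm:main}. We write $x = (x',x'') \in \R^n \times \R^{d-n}$, rotating the coordinates when convenient.

\subsection*{Two preliminary lemmas}
Let $\sigma_{c,A,b}$ be the image of the measure $c\,dy$ on $\R^n$ under $y \mapsto (y,Ay+b)$. For $f \in C^1(\R^d)$ put
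\[
\|f\|_Y = \sup_x\,(1+|x|)^{n+3/4}\big(|f(x)| + (1+|x|)|\nabla f(x)|\big).
\]
The next lemma is a version of \cite[Lemma 3.4]{T1} and of the main computation in \cite{MM}.

\begin{lem}\label{lem:flat}
Let $\nu \in \X$ and $R \ge 1$. Let $\sigma$, $\sigma'$ be flat measures for which $\|\nu-\sigma\|_1$ and $\|\nu-\sigma'\|_1$ are small enough. Then
\begin{align}
\|\sigma-\sigma'\|_R &\lesssim \sup\Big\{\Big|\int f\,d(\sigma-\sigma')\Big|\colon \|f\|_{C^2} \le 1,\ \spt f \subset B_1\Big\}, \label{eq:twoflat}\\
\|\nu-\sigma\|_R &\lesssim \|\nu-\sigma\|_1 + R^{1/2}\alpha^*(\nu), \label{eq:chain}\\
\Big|\int f\,d(\nu-\sigma)\Big| &\lesssim \|f\|_Y\big(\|\nu-\sigma\|_1 + \alpha^*(\nu)\big). \label{eq:tail}
\end{align}
If $f$ vanishes on $B_R$, then \eqref{eq:tail} holds with the extra factor $R^{-1/4}$.
\end{lem}
\begin{proof}
By \eqref{eq:bilat}, in suitable coordinates $\sigma = \sigma_{c,A,b}$ and $\sigma' = \sigma_{c',A',b'}$, where $c, c' \sim 1$ and $A, A', b, b'$ are small. Then $\|\sigma-\sigma'\|_R \lesssim |c-c'|+|A-A'|+|b-b'|$. The quantities $c$, $cb$ and $cA$ are recovered by integrating $\varphi(x')$, $x''\varphi(x')$ and $x''\otimes x'\varphi(x')$, where $\varphi$ is a radial bump function with small support. These functions can be cut off in $x''$. This proves \eqref{eq:twoflat}.

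Since $\|\nu-\sigma\|_R \lesssim 1$, we may assume that the right side of \eqref{eq:chain} is small. Choose almost optimal flat measures for $\nu$ in the balls $B_{2^k}$, $2 \le 2^k \le 2R$, and use $\sigma$ in $B_1$. Comparing consecutive ones by the rescaled \eqref{eq:twoflat}, we get
\[
\|\nu-\sigma\|_R \lesssim \|\nu-\sigma\|_1 + \sum_{2 \le 2^k \le 2R}\alpha(0,2^k).
\]
Now \eqref{eq:mono} gives \eqref{eq:chain}. Finally, cut $f$ into pieces adapted to $B_2$ and to dyadic annuli. The piece at scale $2^k$ contributes at most $C2^{-3k/4}\|f\|_Y\|\nu-\sigma\|_{2^k}$.
\end{proof}

We also need a weighted form of Wiener's lemma.

\begin{lem}\label{lem:wiener}
Let $\gamma > 0$ and $\omega(x) = (1+|x|)^{-k-\gamma}$ on $\R^k$. Let $G \in L^1(\omega)$ be vector-valued and let $K$ be matrix-valued with $|K| \lesssim \omega$. If $K*G = 0$ and $\widehat K(\xi_0)$ is injective, then $\xi_0 \notin \spt\widehat G$.
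\end{lem}
\begin{proof}
After a modulation and multiplication by a constant matrix, $\xi_0 = 0$ and $\int K = I$. Take a Schwartz function $\varphi$ with $\widehat\varphi = 1$ on the unit ball, and write $\varphi_R = R^{-k}\varphi(\cdot/R)$. As $R \to \infty$, the functions $K_{1/R}$ form an approximate identity, and $|K_{1/R}| \lesssim R^{-\gamma}\omega$ outside the unit ball. Since $\omega*\omega \lesssim \omega$, it follows that $|\varphi I - K_{1/R}*\varphi| \le o(1)\omega$. So for large $R$ convolution with $\varphi_RI - K*\varphi_R$ has norm less than one on $L^1(\omega(\cdot/R))$. This operator fixes $G*\chi$ whenever $\widehat\chi \in C_c^\infty(B_{1/R})$. Hence $G*\chi = 0$ for all such $\chi$.
\end{proof}

\subsection*{Bounding the $\alpha$-numbers by the square function}

\begin{lem}\label{lem:reverse}
For every $\tau \in (0,1)$ there are $\lambda \in (0,1/2)$, $\epsilon_\tau > 0$ and $C_\tau < \infty$ such that every $\nu \in \X$ with $\alpha^*(\nu) \le \epsilon_\tau$ satisfies
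\[
\alpha(\nu) \le C_\tau s(\nu) + \tau\alpha^*(\nu) + \tau\int_{B_2}\alpha(\nu_{y,\lambda})\,d\nu(y).
\]
\end{lem}
\begin{proof}
Let $\lambda$ be a small multiple of $\tau$, to be fixed at the end. Suppose that $\nu_j$ violates the claim with $\epsilon_\tau = 1/j$ and $C_\tau = j$. Then $\alpha_j := \alpha(\nu_j)$ is positive and tends to zero, and
\begin{equation}\label{eq:viol}
s(\nu_j) \le \frac{\alpha_j}{j}, \qquad \alpha^*(\nu_j) \le \frac{\alpha_j}{\tau}, \qquad \int_{B_2}\alpha((\nu_j)_{y,\lambda})\,d\nu_j(y) \le \frac{\alpha_j}{\tau}.
\end{equation}
Choose flat measures $\sigma_j$ with $\|\nu_j-\sigma_j\|_1 \le 2\alpha_j$ and put $\Gamma_j = (\nu_j-\sigma_j)/\alpha_j$. By \eqref{eq:chain},
\begin{equation}\label{eq:growth}
\|\Gamma_j\|_R \lesssim_\tau R^{1/2}, \qquad R \ge 1.
\end{equation}
Along a subsequence, $\nu_j$ and $\sigma_j = \sigma_{c_j,A_j,b_j}$ both converge to $\theta\HH^n|_L$, where $\theta > 0$ and $L = \R^n\times\{0\}$. By Lemma \ref{lem:flat} we may also assume that $\Gamma_j(f)$ converges to a limit $\Gamma(f)$ whenever $\|f\|_Y < \infty$. The limit is a distribution of order at most one supported on $L$. Therefore \cite[Theorem 2.3.5]{H}
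\[
\Gamma(f) = g_0(f(\cdot,0)) + \sum_{l=1}^{d-n} g_l(\partial_{n+l}f(\cdot,0)), \qquad f \in C^1_c,
\]
where $g_0$ is a distribution of order at most one and the other $g_l$ are measures on $\R^n$.

\smallskip
\emph{The linearised equation.}
For $x \notin L$ put $U(x) = \Gamma(S(x-\cdot))$, where the singularity is cut off away from $L$. On compact subsets of $\R^d\setminus L$ we have $S*\Gamma_j \to U$ boundedly, and $S*\nu_j/\alpha_j \to 0$ in $L^2$ by \eqref{eq:viol}. The function $S*\sigma_j$ is constant along the directions of $\spt\sigma_j$. Hence $U(x',t)$ does not depend on $x'$.

Fix $\xi_0 \in \R^n\setminus\{0\}$ and $\varphi \in C_c^\infty(\R^n)$ with $\int\varphi = 0$ and $\widehat\varphi(\xi_0) \ne 0$. Put $G_l = g_l*\varphi$. Test \eqref{eq:growth} with $(b*\varphi(-\,\cdot))(x')$ multiplied by a fixed function of $x''$, where $|b| \le 1_{B_R}$. This gives $\int_{B_R}|G_l| \lesssim R^{n+3/2}$, so $G_l \in L^1(\omega)$ for $\omega = (1+|x'|)^{-n-2}$. For $t \ne 0$ the functions
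\[
K_0^t = S(\cdot,t)*\varphi, \qquad K_l^t = -\partial_{n+l}S(\cdot,t)*\varphi
\]
are $O(\omega)$, because $\int\varphi = 0$ and $|\nabla S(x)| \lesssim |x|^{-d-1}$. The identity $U(\cdot,t)*\varphi*\varphi = 0$ becomes
\begin{equation}\label{eq:lin}
\sum_{l=0}^{d-n}K_l^t*G_l = 0, \qquad t \in \R^{d-n}\setminus\{0\}.
\end{equation}
To justify the regrouping of the convolutions, truncate $K^t_l$ to $B_R$. By \eqref{eq:growth} the error is $O(R^{-1/2})$.

Let $k(t) = \int S(x',t)e^{-i\xi_0\cdot x'}\,dx'$. We claim that no pair $(a,b) \in \mathbb{C}\times\mathbb{C}^{d-n}$ other than zero satisfies $ak + b\cdot\nabla k = 0$ on $\R^{d-n}\setminus\{0\}$. For such a pair, \eqref{eq:slice} shows that $(a+ib\cdot\zeta)m(\xi_0,\zeta)$ is a polynomial in $\zeta$, necessarily of degree at most one. Take any line through a point where $a+ib\cdot\zeta \ne 0$. On this line each component of $m(\xi_0,\cdot)$ is a quotient of affine functions which is real and bounded. Such a quotient is constant, since a M\"obius map sends the extended real line onto a circle or an extended line. So $m(\xi_0,\cdot)$ is constant. As $m$ is even, homogeneous and continuous, it is then constant on $\R\xi_0\times\R^{d-n}$. This contradicts (c) and proves the claim.

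Consequently, finitely many of the scalar equations in \eqref{eq:lin} form a system $K*G = 0$ with $\widehat K(\xi_0)$ injective. By Lemma \ref{lem:wiener}, $\xi_0 \notin \spt\widehat{g_l}$. Thus every $g_l$ is a polynomial. Testing \eqref{eq:growth} with dilates of a fixed function shows that $g_0$ is constant and that $(g_1,\ldots,g_{d-n})(y) = Ay+b$ is affine.

\smallskip
\emph{A better flat measure.}
Let $\sigma_j'$ be the flat measure with the parameters $c_j+\alpha_jg_0$, $A_j+\alpha_jA/\theta$ and $b_j+\alpha_jb/\theta$. Then $(\sigma_j'-\sigma_j)/\alpha_j \to \Gamma$ on $C_c^1$. By the Arzel\`a--Ascoli theorem,
\begin{equation}\label{eq:smooth}
\int f\,d(\nu_j-\sigma_j') = o(\alpha_j)
\end{equation}
uniformly for $f$ supported in $B_3$ and bounded in $C^2$. For $y \in \spt\nu_j\cap B_2$, use \eqref{eq:twoflat} and \eqref{eq:smooth} to compare $\sigma_j'$ with an almost optimal flat measure for $\nu_j$ in $B(y,\lambda)$. We obtain, uniformly in $y$,
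\begin{equation}\label{eq:local}
\|(\nu_j-\sigma_j')_{y,\lambda}\|_1 \le C\alpha((\nu_j)_{y,\lambda}) + o(\alpha_j),
\end{equation}
where $C$ does not depend on $\lambda$ or $\tau$.

Take smooth functions $\chi_i$ whose sum is $1$ near $L\cap B_1$, with $|\nabla\chi_i| \lesssim 1/\lambda$ and $\spt\chi_i \subset B(z_i,\lambda/4)$. Here $z_i \in L\cap B_1$, and the balls $B(z_i,\lambda/2)$ have bounded overlap. Let $f$ be $1$-Lipschitz and supported in $B_1$. For large $j$, on the supports of $\nu_j$ and $\sigma_j'$ we have
\[
f = \sum_i f(z_i)\chi_i + \sum_i (f-f(z_i))\chi_i.
\]
Apply \eqref{eq:smooth} to the first sum. The $i$th term of the second sum is $C$-Lipschitz, and it is supported in $B(y,\lambda)$ for every $y \in B(z_i,\lambda/2)$. Apply \eqref{eq:local} to it and average over these $y$ with respect to $\nu_j$. Taking the supremum over $f$ and using \eqref{eq:viol}, we get
\[
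\alpha_j \le o(\alpha_j) + C_1\lambda\int_{B_2}\alpha((\nu_j)_{y,\lambda})\,d\nu_j(y) \le o(\alpha_j) + C_1\lambda\alpha_j/\tau,
\]
with $C_1$ independent of $\lambda$ and $\tau$. This is impossible if $C_1\lambda \le \tau/2$.
\end{proof}

Next we sum this estimate over a stopping time region.

\begin{lem}\label{lem:sum}
There is $\epsilon_* > 0$ with the following property. Let $\nu \in \X$ and let $\rho \ge 0$ and $h \ge 1$ be $\frac1{10}$-Lipschitz functions on $\spt\nu$. Put $dw = h^{-n-1}d\nu$ and $\TT = \{(x,r)\colon \rho(x) < r \le h(x)\}$. Suppose that $w(\{\rho \le 2h\}) < \infty$ and that $\alpha^* \le \epsilon \le \epsilon_*$ on $\TT$. Then for $p = 1,2$
\[
\iint_\TT \alpha^p\,dw\frac{dr}r \lesssim \iint_\TT s^p\,dw\frac{dr}r + \int_{\{\rho < h\}}\alpha^*(x,h(x))^p\,dw(x) + \epsilon^pw(\{0 < \rho \le 2h\}).
\]
\end{lem}
\begin{proof}
Call the left side $I$ and suppose first that $I < \infty$. Apply Lemma \ref{lem:reverse} to $\nu_{x,r}$, take $p$th powers and integrate over $\TT$. For $r \le h(x)$ we have
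\[
\alpha^*(x,r) = \int_r^{h(x)}\Big(\frac rt\Big)^{1/2}\alpha(x,t)\frac{dt}t + \Big(\frac r{h(x)}\Big)^{1/2}\alpha^*(x,h(x)).
\]
So by Young's inequality the term $\tau\alpha^*$ contributes at most $C\tau^pI$ plus a multiple of the second term on the right side.

By H\"older's inequality and Fubini's theorem, the last term of Lemma \ref{lem:reverse} contributes at most
\[
C\tau^p\iint_{\TT'}\alpha(y,\lambda r)^p\,dw(y)\frac{dr}r,
\]
where $(y,r) \in \TT'$ means that $|x-y| \le 2r$ for some $(x,r) \in \TT$. Such a pair satisfies $\rho(y) < 6r/5$ and $h(y) \ge 4r/5$. If $\lambda r > \rho(y)$, then $(y,\lambda r) \in \TT$, and these pairs contribute at most $C\tau^pI$. Otherwise $0 < \rho(y) \le 2h(y)$ and $5\rho(y)/6 < r \le \rho(y)/\lambda$, while $\alpha(y,\lambda r) \lesssim_\lambda \alpha^*(x,r) \le \epsilon$. These pairs contribute at most $C_\lambda\epsilon^pw(\{0 < \rho \le 2h\})$. Now fix $\tau$ so small that the terms $C\tau^pI$ can be absorbed, and put $\epsilon_* = \epsilon_\tau$.

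In general, apply this case to $\max(\rho,th)$ and let $t \to 0$. This shows that $I < \infty$ whenever the right side is finite.
\end{proof}

\subsection*{Coordinates near a flat measure}
Let $\sigma_0 = \theta_0\HH^n|_{\R^n\times\{0\}} \in \X$. We record the density and the slope of a nearby measure through the densities of finitely many projections. Let $\Pi$ consist of the linear maps $\R^d \to \R^n$ given by
\[
\pi_0x = x', \qquad \pi_{kl}x = x' + x''_le_k \quad (1 \le k \le n,\ 1 \le l \le d-n).
\]
Choose a real radial $\psi \in C_c^\infty(\R^n)$, supported in $B_{1/100}$, with $\int\psi = 0$ and $\int_0^\infty|\widehat\psi(t\xi)|^2\,dt/t = 1$ for $\xi \ne 0$. Write $\psi_t = t^{-n}\psi(\cdot/t)$ and put
\[
\phi = \int_1^\infty\psi_t*\psi_t\,\frac{dt}t.
\]
Then $\phi$ is smooth and $\int\phi = 1$. It is supported in $B_{1/50}$, because $\psi*\psi$ is radial and has integral zero. Let $\chi$ be a smooth function on $\R^d$ with $1_{B_{1/4}} \le \chi \le 1_{B_{1/2}}$, and define
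\[
P(\nu) = (P_\pi(\nu))_{\pi \in \Pi}, \qquad P_\pi(\nu) = \int\phi(\pi x)\chi(x)\,d\nu(x).
\]

\begin{lem}\label{lem:coord}
There is $\delta_* > 0$ such that the following holds for $\nu \in \X$.

\textup{(i)} If $D(\nu) \le \delta_*$, then $D(\nu) \sim \alpha(\nu) + |P(\nu)-P(\sigma_0)|$.

\textup{(ii)} Suppose that $x \in \spt\nu$ and $D(x,t) \le \delta_*$ for all $t \in [r,R]$. Let $\pi \in \Pi$ and $f = \pi_\#(\nu|_B)$, where $B(x,R/8) \subset B \subset B(x,R/2)$. Then for $t \in [r,R]$
\begin{gather}
y \in \spt\nu\cap B(x,R/2),\ \ |\pi(y-x)| \le t/50 \quad \Longrightarrow \quad |y-x| \le t/8, \label{eq:cone}\\
|\psi_t*f(z)| \lesssim \alpha(x,t) \qquad \text{if } |z-\pi x| \le t/100. \label{eq:psi}
\end{gather}
Moreover,
\begin{equation}\label{eq:repr}
P_\pi(x,r)-P_\pi(x,R) = \int_r^R\psi_t*\psi_t*f(\pi x)\frac{dt}t = O\Big(\int_r^R\alpha(x,t)\frac{dt}t\Big).
\end{equation}
\end{lem}
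\begin{proof}
If $D(\nu)$ is small, then an almost optimal flat measure $\sigma = \sigma_{c,A,b}$ for $\alpha(\nu)$ has parameters close to $(\theta_0,0,0)$. Its images under $\pi_0$ and $\pi_{kl}$ have the constant densities $c$ and $c/(1+A_{lk})$, and $\chi = 1$ on $\spt\sigma\cap\pi^{-1}(B_{1/50})$. So these densities are the components of $P(\sigma)$, and
\[
|P(\sigma)-P(\sigma_0)| \sim |c-\theta_0|+|A| \gtrsim \|\sigma-\sigma_{\theta_0,0,b}\|_1.
\]
Since $|P(\nu)-P(\sigma)| \lesssim \|\nu-\sigma\|_1$, this gives the upper bound for $D(\nu)$. The lower bound holds because $P$ is constant on small translates of $\sigma_0$. The same comparison with $\sigma$ shows that
\begin{equation}\label{eq:psi0}
\Big|\int\psi(z-\pi y)\chi(y)\,d\nu(y)\Big| \lesssim \alpha(\nu), \qquad |z| \le 1/100.
\end{equation}

For \eqref{eq:cone}, suppose that $t/8 < |y-x| \le R/2$. Applying \eqref{eq:bilat} at the scale $\max(t,2|y-x|)$ gives $|(y-x)''| \le |y-x|/10$. Hence $|\pi(y-x)| \ge \frac45|y-x| > t/50$. By \eqref{eq:cone}, in the integrals which define $\phi_t*f(\pi x)$ and $\psi_t*f(z)$ we may replace $1_B(y)$ by $\chi((y-x)/t)$. So \eqref{eq:psi} follows from \eqref{eq:psi0}, and $P_\pi(x,t) = \phi_t*f(\pi x)$. This gives \eqref{eq:repr}.
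\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:drift}]
Put $\epsilon = \kappa\delta$. Choose finitely many $x_k \in F$ such that the balls $B(x_k,r_k)$, $r_k = r_{x_k}$, are disjoint and $\nu(F) \lesssim \sum_kr_k^n$. We use Lemma \ref{lem:sum} with $h = 1$ and $\rho(y) = \frac1{10}\min_k(r_k+|y-x_k|)$. Then $\TT \subset \mathcal{R}$. If $(y,r) \in \TT$, then $\alpha^*(y,r) \lesssim \alpha^*(x_k,11r) \lesssim \epsilon$ for some $k$. Hence
\begin{equation}\label{eq:l2}
\iint_\TT\alpha^2\,d\nu\frac{dr}r \lesssim \epsilon^2 + \iint_{\mathcal{R}}s^2\,d\nu\frac{dr}r.
\end{equation}

Fix $\pi \in \Pi$ and put $f = \pi_\#(\nu|_{B_{1/4}})$. In $L^2(\R^n\times(0,\infty),dz\,dt/t)$ consider the functions
\[
u_k(z,t) = \psi_t(z-\pi x_k)1_{\{t > r_k\}}, \qquad \Psi(z,t) = \psi_t*f(z)1_\Omega(z,t),
\]
where $\Omega = \bigcup_k\{(z,t)\colon r_k < t \le 1,\ |z-\pi x_k| \le t/100\}$. If $r_k \ge r_l$, then $\langle u_k,u_l\rangle = \phi_{r_k}(\pi x_k-\pi x_l)$. For $k \ne l$ this is zero by \eqref{eq:cone}. So the $u_k$ are orthogonal, and $\|u_k\|^2 = \phi(0)r_k^{-n}$. By \eqref{eq:repr} and Bessel's inequality,
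\[
\sum_kr_k^n|P_\pi(x_k,r_k)-P_\pi(x_k,1)|^2 = \sum_kr_k^n|\langle\Psi,u_k\rangle|^2 \lesssim \|\Psi\|^2.
\]
If $(z,t)$ lies in the $k$th set defining $\Omega$, then by \eqref{eq:psi} and \eqref{eq:mono}
\[
|\Psi(z,t)|^2 \lesssim \alpha(x_k,t)^2 \lesssim t^{-n}\int_{B(x_k,t)}\alpha(y,2t)^2\,d\nu(y).
\]
Here $|z-\pi y| \le 3t$, and $(y,2t) \in \TT$ if $t \le 1/2$. For $t > 1/2$ we simply have $|\Psi| \lesssim \epsilon$. So $\|\Psi\|^2$ is bounded by a multiple of the right side of \eqref{eq:l2}. On the other hand, for small $\kappa$ Lemma \ref{lem:coord}(i) gives $|P(x_k,r_k)-P(x_k,1)| \gtrsim \delta$. Summing over $\pi \in \Pi$ and dividing by $\delta^2$ finishes the proof.
\end{proof}

\section{Proof of the isolation property}\label{sec:isol}

Let $\F$ be as in Proposition \ref{prop:isol}. We select $\sigma_0$ by solving two extremal problems in turn.

\subsection*{The first extremal problem}
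For a Schwartz function $\varphi$ we have
\[
|T\varphi(x)|+(1+|x|)|\nabla T\varphi(x)| \lesssim (1+|x|)^{-d}.
\]
So $T\nu(\varphi) = \int T\varphi\,d\nu$ defines a tempered distribution $T\nu$ for $\nu \in \X$. It agrees with $T_{S,\nu}1$ off $\spt\nu$. The map $\nu \mapsto T\nu$ is continuous and commutes with translations and dilations.

Let $\nu \in \F$ and let $\varphi_r$ be a mollifier supported in $B_r$. The function $\varphi_r*T\nu = (T\varphi)_r*\nu$ is $O(r^{n-d})$. Since $s(\nu) = 0$, it vanishes outside the $r$-neighbourhood of $\spt\nu$. Hence $|\varphi_r*T\nu(x)| \lesssim r^{-d}\nu(B(x,2r))$. Letting $r \to 0$, we see that
\[
T\nu = M_\nu\nu, \qquad M_\nu \in L^\infty(\nu;\R^q), \quad |M_\nu| \lesssim 1.
\]
If $x$ is a Lebesgue point of $M_\nu$, then every limit point $\nu' \in \F$ of $\nu_{x,r}$, $r \to 0$, satisfies $T\nu' = M_\nu(x)\nu'$. So $M_\nu$ takes its values almost everywhere in the non-empty compact set
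\[
\mathcal{M} = \{M \in \R^q\colon T\nu' = M\nu' \text{ for some } \nu' \in \F\}.
\]
Choose $M_0 \in \mathcal{M}$ of largest norm, and put
\[
\F_0 = \{\nu \in \F\colon T\nu = M_0\nu\}, \qquad \Lambda_\nu = |M_0|^2\nu - M_0\cdot T\nu.
\]
The set $\F_0$ is non-empty, compact and invariant. For $M \in \mathcal{M}$ we have $M_0\cdot(M_0-M) \ge \frac12|M_0-M|^2$. Therefore, for $\nu \in \F$,
\begin{equation}\label{eq:defect}
\Lambda_\nu \ge 0, \qquad \text{and} \qquad \Lambda_\nu = 0 \ \Longleftrightarrow \ \nu \in \F_0.
\end{equation}

Let $Z = \{0\}\cup\{\xi \ne 0\colon m(\xi) = M_0\}$. This is a closed symmetric cone, and by (c) it contains no subspace of dimension $d-n+1$. We have
\begin{equation}\label{eq:spec}
\spt\widehat\nu \subset Z, \qquad \nu \in \F_0.
\end{equation}
Indeed, given $\xi_0 \notin Z$, take $\varphi \in C_c^\infty(\R^d)$ with $\int\varphi = 0$ and $\widehat\varphi(\xi_0) \ne 0$. Then Lemma \ref{lem:wiener} applies with $\gamma = 1$, $K = T\varphi-M_0\varphi$ and $G = \varphi*\nu$.

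\begin{lem}
The set $\F_0$ contains a flat measure.
\end{lem}
\begin{proof}
We use the following classical fact: if $\nu$ is supported in a half-space with normal $e$, then $\spt\widehat\nu$ is a union of lines parallel to $e$. Indeed, let $e = e_d$ and suppose that $\widehat\nu = 0$ on a product $O\times J$ of open sets, where $\emptyset \ne J \subset \R$. For $\varphi \in C_c^\infty(O)$ the distribution $g \mapsto \widehat\nu(\varphi\otimes g)$ is the Fourier transform of a measure on a half-line. So it is the boundary value of a holomorphic function. As it vanishes on $J$, it vanishes identically. Thus $\widehat\nu = 0$ on $O\times\R$.

For a subspace $W$ let $\F_W$ consist of those $\nu \in \F_0$ for which $\spt\widehat\nu$ lies in the closed cone $\{\xi\colon \xi+W \subset Z\}$. This set is compact and invariant, and $\F_{\{0\}} = \F_0$ by \eqref{eq:spec}. Choose $W$ of largest dimension with $\F_W \ne \emptyset$. A non-empty closed cone contains the origin, so $W \subset Z$. Hence $\dim W \le d-n$.

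Take $\nu \in \F_W$. Let $y \notin \spt\nu$, let $x$ be a nearest point of $\spt\nu$, and put $e = y-x$. Any limit point of $\nu_{x,r}$, $r \to 0$, belongs to $\F_W$ and is supported in a half-space with normal $e$. It therefore belongs to $\F_{W+\R e}$, and so $e \in W$. Thus the gradient of $d(\cdot,\spt\nu)$ lies in $W$ almost everywhere, and $\spt\nu$ is invariant under translations by $W^\perp$. In particular, $\spt\nu$ contains an $n$-plane $L$. Since $\nu \sim \HH^n|_{\spt\nu}$, the differentiation theorem shows that for almost every $x \in L$ the measures $\nu_{x,r}$ converge to a flat measure as $r \to 0$. This measure lies in $\F_0$.
\end{proof}

\subsection*{The second extremal problem}
Among the flat measures in $\F_0$ choose $\sigma_0$ with the least density $\theta_0$. Take coordinates in which $\spt\sigma_0 = \R^n\times\{0\}$.

\begin{lem}\label{lem:rigid}
If $\delta_1 > 0$ is small enough, then every $\nu \in \F_0$ with $\sup_{R \ge 1}D(0,R) \le \delta_1$ is flat.
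\end{lem}
\begin{proof}
By \eqref{eq:bilat} we have $|x''| \le \eta(1+|x|)$ on $E = \spt\nu$, where $\eta \to 0$ as $\delta_1 \to 0$. We first show that
\begin{equation}\label{eq:gap}
\widehat\nu = 0 \quad \text{on } \{|\xi''| < |\xi'|\}.
\end{equation}
This is unique continuation of Holmgren type (compare \cite[Section 8.5]{H}), and we prove it directly. For $t \ge 1$ consider the entire function
\[
F_t(\zeta) = \int e^{-|x|^2/t-ix\cdot\zeta}\,d\nu(x).
\]
On $\R^d$ it is the convolution of the tempered distribution $\widehat\nu$ with $ct^{d/2}e^{-t|\xi|^2/4}$. So $F_t \to \widehat\nu$ as $t \to \infty$, and for $b > 0$
\begin{equation}\label{eq:gauss}
|F_t(\xi)| \le Ce^{-b^2t/20} \qqu\text{if } d(\xi,\spt\widehat\nu) \ge b,
\end{equation}
where $C$ is locally bounded in $\xi$ and $b$.

For a unit vector $u \in \R^n$ the subspace $\R u\times\R^{d-n}$ is not contained in the closed symmetric cone $Z$. So $(u,v) \notin Z$ for some $v$. By compactness there are $A \ge 1$ and $b \in (0,1)$ such that for each $u$ we can choose $v$ with $|v| \le A$ and $d((u,v),Z) \ge 2b$. Let $\xi = (\varrho u,\xi'')$, where $|\xi''| < \varrho$, and consider
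\[
H(z) = F_t(\varrho u,\ \xi''+z(\varrho v-\xi'')), \qquad z \in \mathbb{C},\ |z| \le 2.
\]
On the whole disc,
\[
|H(z)| \le \int e^{-|x|^2/t+4A\varrho\eta(1+|x|)}\,d\nu(x) \le Ct^{n/2}e^{8A^2\eta^2\varrho^2t}.
\]
On the real interval $|z-1| \le b/(2A)$, \eqref{eq:spec} and \eqref{eq:gauss} give $|H| \le Ce^{-b^2\varrho^2t/20}$. Let $\gamma = \gamma(A,b) > 0$ be the harmonic measure at $0$ of this interval in the slit disc. By the two constants theorem,
\[
|F_t(\xi)| = |H(0)| \le Ct^{n/2}\exp\big(\varrho^2t(8A^2\eta^2-\gamma b^2/20)\big).
\]
For small $\eta$ this tends to zero, locally uniformly in $\xi$. This proves \eqref{eq:gap}.

Let $L$ be an $n$-dimensional subspace close to $\R^n\times\{0\}$ and let $\pi_L$ be the orthogonal projection onto it. Then $|x| \lesssim 1+|\pi_Lx|$ on $E$, so $(\pi_L)_\#\nu(B_R) \lesssim R^n$ for $R \ge 1$. The Fourier transform of $(\pi_L)_\#\nu$ is the limit of $F_t|_L$, so it is supported at the origin. Thus $(\pi_L)_\#\nu$ is a polynomial, and by its growth it is a constant multiple of $\HH^n|_L$. The Fourier transform of $x''\nu$ also vanishes on the cone in \eqref{eq:gap}. Hence the same argument, with \eqref{eq:gauss} applied to $x''\nu$, shows that $(\pi_0)_\#(x''\nu)$ is an affine function. We may therefore write
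\begin{equation}\label{eq:proj}
(\pi_0)_\#\nu = c\,dy, \qquad (\pi_0)_\#(x''\nu) = c\,g(y)\,dy,
\end{equation}
where $g$ is affine. By \eqref{eq:cone} and Lemma \ref{lem:coord}(i), $c = P_{\pi_0}(\nu) < 2\theta_0$ if $\delta_1$ is small.

By the Besicovitch--Federer theorem \cite[Theorem 18.1]{Ma}, the purely unrectifiable part of $E$ has a null projection onto one of the subspaces $L$ above. It therefore has $\nu$-measure zero. So $E$ is rectifiable and $\nu = \theta\HH^n|_E$. At almost every $x \in E$ the measures $\nu_{x,r}$ converge to a flat measure of density $\theta(x)$, which lies in $\F_0$. Hence $\theta \ge \theta_0$ almost everywhere. By the area formula,
\[
\theta_0\,\#(E\cap\pi_0^{-1}(y)) \le c < 2\theta_0 \qquad \text{for almost every } y \in \R^n.
\]
So almost every fibre contains at most one point. By \eqref{eq:proj} this point is $(y,g(y))$, and $\nu$ is flat.
\end{proof}

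It remains to pass from $\F_0$ to $\F$. We will see that a measure which is $\delta$-close to $\sigma_0$ at large scales can stray from $\sigma_0$ at small scales only on a set of measure $O(\delta)$.

\begin{proof}[Proof of Proposition \ref{prop:isol}]
Fix $\delta_1 \le \min(\delta_*,\epsilon_*/2)$ for which Lemma \ref{lem:rigid} holds. Let $\epsilon_1$ be a small multiple of $\delta_1$, to be chosen below. The set of $\nu' \in \F$ with $\alpha(\nu') = \epsilon_1$ and $\sup_{R \ge 1}D(\nu'_{0,R}) \le \delta_1$ is compact. By Lemma \ref{lem:rigid} it misses $\F_0$. So by \eqref{eq:defect} and the continuity of $\nu' \mapsto \Lambda_{\nu'}$ there is $A \ge 10$ such that
\begin{equation}\label{eq:lower}
\Lambda_{\nu'}(B_A) \ge 1/A \qquad \text{for all } \nu' \text{ in this set}.
\end{equation}

Now let $\delta$ be much smaller than $\epsilon_1$, and let $\nu \in \F$ satisfy $D(0,R) \le \delta$ for all $R \ge 1$. Then
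\begin{equation}\label{eq:upper}
\Lambda_\nu(B_R) \lesssim \delta R^n, \qquad R \ge 1.
\end{equation}
Indeed, take a smooth $\varphi$ with $1_{B_1} \le \varphi \le 1_{B_2}$ and put $f = |M_0|^2\varphi-M_0\cdot T\varphi$. Then $R^{-n}\Lambda_\nu(B_R) \le \int f\,d\nu_{0,R}$ and $\|f\|_Y \lesssim 1$. The integral of $f$ against every translate of $\sigma_0$ is zero, since $T\sigma_0 = M_0\sigma_0$. So \eqref{eq:upper} follows from \eqref{eq:tail}.

Put $h(x) = 1+|x|/10$ and $dw = h^{-n-1}d\nu$, and note that $w(\R^d) \lesssim 1$. By \eqref{eq:mono},
\begin{equation}\label{eq:top}
D(x,r)+\alpha^*(x,r) \lesssim \delta \qquad \text{for } x \in \spt\nu,\ r \ge h(x)/100.
\end{equation}
Let $r_x$ be the largest $r$ with $\alpha(x,r) \ge \epsilon_1$ or $D(x,r) \ge \delta_1$, and put $r_x = 0$ if there is none. By \eqref{eq:top}, $r_x \le h(x)/100$. The function
\[
\rho(y) = \sup_{x \in \spt\nu}\big(r_x-|x-y|/10\big)_+
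\]
is $\frac1{10}$-Lipschitz and satisfies $r_y \le \rho(y) \le h(y)/100$. In the notation of Lemma \ref{lem:sum} we have $\alpha^* \le 2\epsilon_1$ and $s = 0$ on $\TT$. That lemma and \eqref{eq:top} give
\begin{equation}\label{eq:I}
I := \iint_\TT\alpha\,dw\frac{dr}r \lesssim \delta+\epsilon_1w(\{\rho > 0\}) < \infty.
\end{equation}

If $\rho(y) > 0$, choose $x$ with $r_x-|x-y|/10 > \rho(y)/2$. Then $|x-y| < 10r_x$, $r_x > \rho(y)/2$ and $h(x) \sim h(y)$. There are two cases.

Suppose first that $\alpha(x,r_x) = \epsilon_1$. Applied to $\nu_{x,r_x}$, \eqref{eq:lower} gives $\Lambda_\nu(B(x,Ar_x)) \ge r_x^n/A$. By the covering lemma and \eqref{eq:upper}, the points $y \in B_R$ of this kind have $\nu$-measure $O_A(\delta R^n)$ for each $R \ge 1$. So all the points of this kind have $w$-measure $O_A(\delta)$.

Otherwise $D(x,r_x) = \delta_1$. By Lemma \ref{lem:coord}, \eqref{eq:mono} and \eqref{eq:top},
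\[
\delta_1 \lesssim \epsilon_1+\int_{r_x}^{h(x)}\alpha(x,t)\frac{dt}t \lesssim \epsilon_1+\int_{11r_x}^{11h(x)}\alpha(y,t)\frac{dt}t \lesssim \epsilon_1+\int_{\rho(y)}^{h(y)}\alpha(y,t)\frac{dt}t.
\]
If $\epsilon_1/\delta_1$ is small, Chebyshev's inequality shows that the points of this kind have $w$-measure $O(I/\delta_1)$.

We have proved that $w(\{\rho > 0\}) \le C_A\delta+CI/\delta_1$. Here $C$, like the constant in \eqref{eq:I}, does not depend on $\epsilon_1$. Choosing $\epsilon_1/\delta_1$ small enough, we conclude that
\[
I+w(\{\rho > 0\}) \le C'\delta,
\]
with $C'$ independent of $\delta$ and $\nu$. If $\rho(y) = 0$ and $0 < \lambda < 1/2$, then by \eqref{eq:mono} $\alpha(y,\lambda) \lesssim \int_{\rho(y)}^{h(y)}\alpha(y,t)\,dt/t$. At the other points $\alpha(y,\lambda) \lesssim 1$. Hence
\[
\int_{B_2}\alpha(y,\lambda)\,d\nu(y) \lesssim C'\delta, \qquad \text{uniformly in } 0 < \lambda < 1/2.
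\]
Finally, let $\tau \in (0,1)$ and $2\delta \le \epsilon_\tau$. Since $s(\nu) = 0$ and $\alpha^*(\nu) \le 2\delta$, Lemma \ref{lem:reverse} gives $\alpha(\nu) \le C''\tau\delta$, where $C''$ does not depend on $\tau$ or $\delta$. It remains to take $\tau < \kappa/C''$.
\end{proof}

\end{document}
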